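\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}

\title{Minimum $k$-Cuts in Weighted Surface Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe a deterministic algorithm that finds a minimum-weight set of edges whose deletion breaks a surface-embedded graph into at least $k$ components. For an undirected graph of size $n$ with arbitrary non-negative real edge weights, embedded on a surface of genus $g$, the algorithm runs in $2^{O(k)}n+g^{O(k)}$ time. Thus the weighted minimum $k$-cut problem is fixed-parameter tractable in planar graphs and in graphs of bounded genus, and it can be solved in linear time for every fixed $k$. In all earlier exact algorithms that we know of, the exponent of $n$ grows with $k$, even for planar graphs.

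Our algorithm uses the dual graph to obtain, in linear time, a single spanning forest with $O(g+k)$ components that a minimum $k$-cut crosses only $O(k)$ times. The exponent in the term $g^{O(k)}$ is optimal up to a constant factor, unless the Exponential Time Hypothesis fails.
\end{abstract}

\section{Introduction}

Cut problems tend to become easier when the input graph is drawn on a surface, because a cut in the graph turns into a system of curves in the dual graph. For cuts into two pieces, this correspondence has led to algorithms that run in $O(n\log\log n)$ time for arbitrary edge weights, first in the plane \cite{INSW,LS} and then on any fixed orientable surface \cite{CEFN}.

Cuts into more pieces have not fared as well. The \emph{minimum $k$-cut} problem asks for the lightest set of edges whose deletion leaves at least $k$ components. In general graphs the problem is W[1]-hard with parameter $k$ \cite{DEFPR}, so we do not expect a running time of the form $f(k)n^{O(1)}$. Kawarabayashi and Thorup \cite{KT} achieved such a running time in 2011 for \emph{simple unweighted} graphs of bounded genus, where an optimal cut has only $O(k)$ edges. In a weighted graph, an optimal cut can contain a constant fraction of all the edges. To our knowledge, it has remained open whether the weighted problem is fixed-parameter tractable, even in the plane. The nearest relative of the problem gives little encouragement: separating $k$ \emph{specified} vertices of a planar graph is W[1]-hard \cite{Marx}.

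This paper answers the question affirmatively. We compute a minimum $k$-cut of a weighted graph on a surface of genus $g$ in $2^{O(k)}n+g^{O(k)}$ time.

In outline, our approach resembles the one that Chambers, Erickson, Fox, and Nayyeri \cite{CEFN} use for cuts into two pieces. They describe a cut by the $\mathbb{Z}_2$-homology of its dual, prove that the optimal dual subgraph crosses a precomputed reference structure only a few times, and then optimize over the possible crossing patterns. Their reference structure is a system of shortest paths, which suits problems where the faces to be separated are known. Our problem has no such faces, and guessing them would cost a factor of roughly $n^k$. We instead use a reference structure that reaches \emph{every} dual face, namely a spanning forest of the input graph.

A crossing bound alone is not enough, since there are $n^{\Theta(k)}$ ways to place $\Theta(k)$ crossings on a forest. We coarsen the forest into larger and larger clusters, each with a constant number of neighbors. At every stage the optimal cut splits only $O(k)$ clusters, and groups of split clusters that do not touch can be optimized separately.

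\subsection{Past results}

\subsubsection*{Minimum $k$-cuts in general graphs}

Goldschmidt and Hochbaum \cite{GH} proved that the problem is NP-hard when $k$ is part of the input, and they solved it in $N^{O(k^2)}$ time for graphs with $N$ vertices. Karger and Stein \cite{KS} gave a randomized algorithm with exponent $2k-2$, and Thorup \cite{Thorup} gave a deterministic algorithm with exponent $2k$. Gupta, Harris, Lee, and Li \cite{GHLL} lowered the randomized bound to $N^{k+o(1)}$ for fixed $k$. Lokshtanov, Saurabh, and Surianarayanan \cite{LSS} compute a $(1+\varepsilon)$-approximation in $(k/\varepsilon)^{O(k)}N^{O(1)}$ time.

\subsubsection*{Planar and surface graphs}

Hochbaum and Shmoys \cite{HS} used planar duality to find minimum $3$-cuts in unweighted graphs. The planar multiterminal cut algorithm of Dahlhaus et al.\ \cite{DJPSY} yields an $n^{O(k)}$-time algorithm for weighted $k$-cuts by trying every set of terminals. The algorithm of Kawarabayashi and Thorup \cite{KT} runs in linear time on a fixed surface when the \emph{number of edges} in the cut is bounded. For weighted graphs, Bateni, Farhadi, and Hajiaghayi \cite{BFH} describe an approximation scheme that applies to all graphs with a fixed excluded minor. For $k=2$, Chambers et al.\ \cite{CEFN} obtain the exact optimum in $g^{O(g)}n\log\log n$ or $2^{O(g)}n\log n$ time.

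\subsubsection*{Thin trees and merge sequences}

Karger \cite{Karger} and Thorup \cite{Thorup} find optimal cuts by packing many spanning trees, at least one of which has few edges in the cut. Oveis Gharan and Saberi \cite{OS} construct a single \emph{thin} spanning tree in a highly edge-connected surface graph by repeatedly selecting the middle edge of a long path of degree-$2$ vertices in the dual. We use their selection rule. Our version assumes nothing about connectivity, measures thinness against the minimum $k$-cut, loses no factor that depends on the genus, and runs in linear time.

Our clusters are a variant of Frederickson's topology trees \cite{Fred}. Dynamic programming over small connected sets along a bounded-degree merge sequence is due to Guillemot and Marx \cite{GM}, and it was developed further in the theory of twin-width \cite{TW3}. That method is normally used to find solutions with few elements. Our crossing bound is what allows it to find a cut with arbitrarily many edges.

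\subsection{New results and organization}

Section~\ref{S:notation} fixes terminology and states the duality we need. In Section~\ref{S:forest}, we construct a spanning forest that has at most $28k$ edges in a minimum $k$-cut. In Section~\ref{S:clusters}, we merge vertices along this forest until $O(g+k)$ clusters remain, without ever creating a cluster with many neighbors. Both steps take $O(n)$ time, with constants independent of $k$ and $g$.

Section~\ref{S:patterns} shows that a cut can pass through a group of $O(k)$ clusters in only $2^{O(k)}$ relevant ways, and uses this bound to prove our main result, Theorem~\ref{T:main}. The genus affects only the last step, which works on a graph of size $O(g+k)$. Finally, Section~\ref{S:hard} explains why the cost of that step cannot be reduced to $g^{o(k)}$.

\section{Notation and Terminology}
\label{S:notation}

\subsection{Cuts and partitions}

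The input is a connected undirected graph $G=(V,E)$, a weight function $w\colon E\to\mathbb{R}_{\ge 0}$, and an integer $k$ with $2\le k\le |V|$. Loops and parallel edges are allowed, and we write $n=|V|+|E|$. A disconnected graph can first be connected by edges of weight zero. Arithmetic operations and comparisons on weights take constant time.

A \textbf{$k$-cut} is a set $X\subseteq E$ such that $G\setminus X$ has at least $k$ components. Let $\lambda$ denote the minimum weight of a $k$-cut. We can test in $O(n)$ time whether the edges of weight zero form a $k$-cut, so we assume that $\lambda>0$.

For $S\subseteq V$, let $\delta(S)$ be the set of edges with exactly one endpoint in $S$. For a partition $\cP$ of $V$, let $\delta(\cP)$ be the set of edges whose endpoints lie in different parts. Every $k$-cut $X$ contains the $k$-cut $\delta(\cP)$, where $\cP$ lists the components of $G\setminus X$. Hence some minimum $k$-cut has the form $\delta(\cP)$.

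\subsection{Embeddings}

We assume that $G$ is given with a \textbf{cellular embedding} on a compact connected surface $\Sigma$ of genus $g$ without boundary. This is a drawing without crossings in which every face is an open disk; see Mohar and Thomassen \cite{MT} for background. The surface may be orientable or not. In both cases its Euler characteristic is at least $2-2g$, and Euler's formula gives two standard bounds.
\begin{itemize}
\item[(E1)] A cellularly embedded graph with $N$ faces and minimum degree at least $3$ has at most $3N+6g$ edges.
\item[(E2)] A simple graph with $N$ vertices that embeds on $\Sigma$ has at most $3N+6g$ edges.
\end{itemize}
In either case, twice the number of edges is at most $7N$ when $N\ge 12g$.

\subsection{Duality between $k$-cuts and boundary subgraphs}

The \textbf{dual graph} $G^*$ has one vertex in each face of $G$ and one edge $e^*$ crossing each edge $e$ of $G$. It is cellularly embedded on $\Sigma$, and each of its faces contains exactly one vertex of $G$. We give $e^*$ the weight of $e$. For $X\subseteq E$, we write $X^*$ for the subgraph formed by the corresponding dual edges and their endpoints.

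A subgraph of $G^*$ is a \textbf{boundary subgraph}, or is null-homologous over $\mathbb{Z}_2$, if it is the sum modulo $2$ of the boundaries of some faces. All degrees in a boundary subgraph are even. Chambers et al.\ \cite[Section 7]{CEFN} identify cuts into two pieces with boundary subgraphs of the dual. We need the following consequence for more pieces.

\begin{lemma}
\label{L:dual}
For every partition $\cP$ of $V$, the graph $\delta(\cP)^*$ is a union of boundary subgraphs. In particular, each of its vertices has degree at least $2$.
\end{lemma}

\begin{proof}
We have $\delta(\cP)=\bigcup_{S\in\cP}\delta(S)$, and $\delta(S)^*$ is the sum of the boundaries of the dual faces that contain the vertices of $S$. Each vertex of $\delta(\cP)^*$ has positive even degree in at least one of these subgraphs.
\end{proof}

\section{A Forest with Few Crossings}
\label{S:forest}

\subsection{Construction}

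We maintain a cellularly embedded subgraph $K$ of $G^*$ and a spanning forest $F$ of $G$, with the following invariant: two vertices of $G$ lie in the same face of $K$ if and only if they lie in the same component of $F$. Some vertices of $K$ are designated as \textbf{nodes}, and all other vertices of $K$ have degree $2$. The nodes divide $K$ into paths, possibly closed, which we call \textbf{threads}. Each thread has two sides, and each side belongs to one face of $K$.

Initially $K=G^*$, every vertex of $K$ is a node, and $F$ has no edges. As long as the number $N$ of faces of $K$ exceeds $12g+2k$, we perform the following round.

\begin{enumerate}
\item While some node has degree less than $3$, simplify $K$ as follows. If the node has degree $1$, \emph{prune} its thread, by deleting the whole thread except for its other endpoint. If the node has degree $2$, concatenate its two threads and stop calling it a node. (These threads are distinct, since otherwise $K$ would be a cycle and would have at most two faces.)

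\item For each face $f$, find a heaviest thread $p(f)$ that has $f$ on one side and a different face on the other. Compute a median $\theta$ of the $N$ weights $w(p(f))$, so that at least $N/2$ of them are at least $\theta$ and at least $N/2$ are at most $\theta$.

\item Regard the threads $p(f)$ of weight at least $\theta$ as edges of a graph on the faces of $K$, and \emph{select} the threads in a maximal forest of this graph. For each selected thread, with edges $e_1^*,\dots,e_r^*$ in order, find the first index $j$ such that $e_1^*,\dots,e_j^*$ carry at least half of its weight. \emph{Mark} the edge $e_j^*$, add $e_j$ to $F$, and delete the edges and interior vertices of the thread from $K$.
\end{enumerate}

Step 1 does not change which vertices of $G$ share a face. Because the selected threads form a forest on the faces, each deletion in Step 3 merges two different disks into one disk, and the new edge of $F$ joins the two corresponding components. Thus $K$ stays cellular and the invariant is preserved.

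\begin{lemma}
\label{L:foresttime}
The construction takes $O(n)$ time, and the final forest $F$ has at most $12g+2k$ components.
\end{lemma}

\begin{proof}
The bound on components is the stopping condition. For each thread we store its end nodes, its two faces, its weight, and a doubly linked list of its edges. With linear-time median selection, a round takes time linear in the number of threads present at its start, plus the time to scan the selected threads. Each edge is scanned at most once overall, because it is then deleted.

After Step 1 there are $O(N)$ threads, by (E1). The graph in Step 3 has no loops, and its edges touch at least $N/2$ faces, so we select at least $N/4$ threads. The number of faces therefore decreases geometrically, and the total time is $O(n)$.
\end{proof}

The algorithm does not know $\lambda$. Nevertheless, every thread it selects is heavy compared with $\lambda/k$.

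\begin{lemma}
\label{L:heavy}
Every selected thread has weight at least $\lambda/(14k)$.
\end{lemma}

\begin{proof}
Consider any round just after Step 2. By (E1), the faces of $K$ have at most $7N$ sides in total. At least $N/2>k$ faces $f$ satisfy $w(p(f))\le\theta$, and these faces have at most $14$ sides on average. Choose the $k-1$ of them with the fewest sides.

At most $14(k-1)$ threads separate a chosen face from a different face, and each of them has weight at most $\theta$. Deleting the corresponding edges of $G$ separates the vertices in each chosen face from all other vertices. Every face contains a vertex of $G$, and some face is not chosen, so these edges form a $k$-cut. Hence $\lambda\le 14(k-1)\theta$.
\end{proof}

\subsection{Crossing bound}

A cut may contain a marked edge without containing much of its thread, so we cannot charge each marked edge to its own thread. Lemma~\ref{L:dual} lets us make the charge on average.

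\begin{lemma}
\label{L:crossing}
For every partition $\cP$ of $V$, we have
\[
|F\cap\delta(\cP)|\;\le\;28k\cdot\frac{w(\delta(\cP))}{\lambda}.
\]
\end{lemma}

\begin{proof}
Let $K$ be the subgraph that remains at the end of the construction. We assign an \emph{exit edge} to each vertex $v$ of $G^*$ outside $K$. If $v$ was deleted with a pruned thread, its exit edge is the edge of that thread leading from $v$ toward the endpoint that was kept. If $v$ was deleted with a selected thread, its exit edge is the edge of that thread leading from $v$ away from the marked edge. Every edge of $G^*$ either belongs to $K$, or is marked, or is the exit edge of exactly one vertex. The exit edges contain no directed cycle, because following them leads to an endpoint of the current thread, which is deleted later or not at all.

Divide each selected thread into two \emph{halves} of equal weight, by sharing the weight of its marked edge between the two sides. This is possible by the choice of the marked edge. Each half has weight at least $\lambda/(28k)$ by Lemma~\ref{L:heavy}, and no weight is counted in two halves.

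Let $H=\delta(\cP)^*$, and let $s=|F\cap\delta(\cP)|$ be the number of marked edges in $H$. Consider the $2s$ halves that start at these edges, and call such a half \emph{complete} if all its edges lie in $H$. It suffices to show that at least $s$ halves are complete.

A \emph{sink} is a vertex of $H$ outside $K$ whose exit edge is not in $H$. If a half is not complete, then walking along it from its marked edge, we meet a first edge that is not in $H$. This edge is the exit edge of a sink. Different halves have different unmarked edges, so the number of incomplete halves is at most the number of sinks.

For each sink $z$, let $U_z$ be the set of vertices that reach $z$ by following exit edges in $H$, including $z$ itself. These sets are pairwise disjoint and contain no vertex of $K$. Consider an unmarked edge $uv$ of $H$ with $u\in U_z$. It is not in $K$, so it is the exit edge of $u$ or of $v$. In the first case $v$ lies on the route from $u$ to $z$, and in the second case $v$ reaches $z$ through $u$. In both cases $v\in U_z$. Thus the unmarked edges of $H$ that touch $U_z$ are exactly the $|U_z|-1$ exit edges of the vertices in $U_z\setminus\{z\}$.

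These edges contribute $2|U_z|-2$ to the total degree of $U_z$ in $H$, and Lemma~\ref{L:dual} implies that this total is at least $2|U_z|$. So $U_z$ contains at least two ends of marked edges of $H$. There are only $2s$ such ends, and therefore at most $s$ sinks. It follows that at least $s$ halves are complete, and $w(H)\ge s\lambda/(28k)$.
\end{proof}

For the rest of the algorithm, we set $q=28k$. For the analysis, we fix a partition $\cP^\circ$ such that $X^\circ=\delta(\cP^\circ)$ is a minimum $k$-cut. Lemma~\ref{L:crossing} gives
\begin{equation}
\label{E:q}
|F\cap X^\circ|\le q.
\end{equation}

\section{Clusters with Few Neighbors}
\label{S:clusters}

We first reduce the maximum degree of $G$ to $3$. Replace each vertex of degree $d>3$ by a path with $d$ vertices, and attach the incident edges to this path in their cyclic order around the old vertex. Give each new edge weight $1+w(E)$, and add it to $F$. The new graph has size $O(n)$ and embeds on the same surface. No minimum $k$-cut uses a new edge, so the minimum $k$-cuts are unchanged. The number of components of $F$ is also unchanged, and \eqref{E:q} still holds when we place each new path in the part of its old vertex. From now on, $G$ and $F$ denote the modified graph and forest.

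A \textbf{clustering} is a partition of $V$ into \textbf{clusters}, each of which induces a connected subgraph of $F$. Two different clusters are \textbf{neighbors} if some edge of $G$ joins them. The set of all edges between two neighbors is called a \textbf{link}. Let $D=336$; we make no attempt to optimize constants.

\begin{lemma}
\label{L:clusters}
In $O(n)$ time, we can compute a sequence of clusterings $\cC_0,\cC_1,\dots,\cC_m$ with the following properties.
\begin{itemize}
\item Every cluster of $\cC_0$ is a single vertex, and $\cC_m$ has $O(g+k)$ clusters.
\item Each $\cC_{i+1}$ is obtained from $\cC_i$ by merging two clusters.
\item In each $\cC_i$, every cluster has at most $D$ neighbors.
\end{itemize}
\end{lemma}

\begin{proof}
We also maintain the invariant that at most three edges of $F$ leave each cluster. Both degree bounds hold in $\cC_0$. We proceed in rounds, as long as the number $N$ of clusters is at least $8(12g+2k)$.

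Contracting the clusters turns $F$ into a forest $F'$ with $N$ vertices and maximum degree at most $3$. By Lemma~\ref{L:foresttime}, this forest has at least $7N/8$ edges. A forest has no more vertices of degree $3$ than leaves, so at most $N/2$ vertices of $F'$ have degree $3$, and at most $N/2$ edges of $F'$ join two such vertices.

The neighbor relation defines a simple minor of $G$, whose total degree is at most $7N$ by (E2). Hence at most $14N/D=N/24$ clusters have more than $D/2$ neighbors, and these clusters touch at most $N/8$ edges of $F'$.

Thus at least $N/4$ edges of $F'$ join two clusters that each have at most $D/2$ neighbors and that do not both have degree $3$ in $F'$. Each edge of $F'$ touches at most four others, so we can greedily choose a matching of at least $N/20$ such edges. Merge the matched pairs one at a time. Each new cluster has at most $D$ neighbors, and at most three edges of $F$ leave it. A merge increases neither quantity for any other cluster.

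Each merge changes $O(1)$ links. We represent the union of two links by a new record that points to both, together with its total weight and its number of edges in $F$. A round then takes $O(N)$ time, and $N$ decreases geometrically.
\end{proof}

Call a cluster \textbf{split} if it meets more than one part of $\cP^\circ$. Clusters are connected in $F$, so each split cluster contains both endpoints of some edge of $F\cap X^\circ$. Inequality \eqref{E:q} now gives the first claim below, and the others follow from the definition of $X^\circ$.

\begin{corollary}
\label{C:split}
Each clustering $\cC_i$ has at most $q$ split clusters. No edge inside an unsplit cluster belongs to $X^\circ$, and each link between two unsplit clusters is either contained in $X^\circ$ or disjoint from it.
\end{corollary}

\section{Enumerating Crossing Patterns}
\label{S:patterns}

\subsection{Patterns}

Let $\cS$ be a set of clusters in one of our clusterings, and let $E(\cS)$ be the set of edges with at least one endpoint in a cluster of $\cS$. We define a graph $G_\cS$ with edge set $E(\cS)$. It contains all vertices of the clusters in $\cS$, and one \textbf{terminal} for each cluster outside $\cS$ that neighbors a cluster of $\cS$. Every edge endpoint in such an outside cluster is replaced by the corresponding terminal.

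The \textbf{pattern} of a set $X\subseteq E(\cS)$ is the triple $(\pi,c,t)$, where
\begin{itemize}
\item $\pi$ is the partition of the terminals according to the components of $G_\cS\setminus X$,
\item $c$ is the number of components of $G_\cS\setminus X$ that contain no terminal, and
\item $t=|X\cap F|$.
\end{itemize}
The number of partitions of the terminals can be superexponential in $|\cS|$, but few of them occur when $t$ is small.

\begin{lemma}
\label{L:count}
For any set $\cS$ of $s\ge1$ clusters and any integer $t\ge0$, the sets $X\subseteq E(\cS)$ with $|X\cap F|=t$ have only $2^{O(s+t)}$ different patterns.
\end{lemma}

\begin{proof}
Each cluster of $\cS$ is spanned by a subtree of $F$. Deleting $X$ breaks these $s$ subtrees into at most $s+t$ \emph{pieces}, so $c\le s+t$. Contract every piece in $G_\cS\setminus X$. There are at most $Ds$ terminals, so the resulting graph has at most $M=(D+1)s+t$ vertices. Each of these vertices is associated with a cluster, and adjacent vertices are associated with equal or neighboring clusters.

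In each component that contains a terminal, choose a spanning tree rooted at a terminal. We encode $\pi$ as follows. First record the set of roots, which has at most $2^{Ds}$ possible values. Then, taking the roots in a fixed order, record a depth-first traversal of each tree. When the traversal descends to a child, record whether the child belongs to the current cluster or to its $j$th neighbor, where $1\le j\le D$. When the traversal finishes a vertex, record a special symbol.

The result is a word of length at most $2M$ over an alphabet of size $D+2$. Together with the roots, it determines the cluster of every vertex in every tree. It therefore determines which terminals lie in each tree, and so it determines $\pi$.
\end{proof}

\subsection{Assembling partial cuts}

Fix sets of clusters $\cA\subseteq\cS$, and let $\cA_1,\dots,\cA_p$ be the connected components of $\cA$ under the neighbor relation. Call a link \textbf{free} if it touches a cluster of $\cS$ but no cluster of $\cA$. Then $E(\cS)$ is the disjoint union of the sets $E(\cA_j)$, the free links, and the edges inside clusters of $\cS\setminus\cA$.

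Given sets $X_j\subseteq E(\cA_j)$ for $1\le j\le p$ and a set $Z$ of free links, their \textbf{assembly} is the union of all the sets $X_j$ and all the links in $Z$. Its weight is the sum of the weights of these constituents.

\begin{lemma}
\label{L:assembly}
For fixed $\cA$ and $\cS$, the pattern of an assembly depends only on $Z$ and on the patterns $(\pi_j,c_j,t_j)$ of the sets $X_j$. It can be computed from this data in time polynomial in $|\cS|$.
\end{lemma}

\begin{proof}
Let $X$ be the assembly. The number $|X\cap F|$ is a sum over its constituents. Each cluster of $\cS\setminus\cA$ remains connected after we delete $X$, so contracting these clusters does not change the components of $G_\cS\setminus X$.

Define a \emph{summary graph} whose vertices are the clusters of $\cS\setminus\cA$ and the terminals of $G_\cS$. These vertices include the terminals of every graph $G_{\cA_j}$. Join two vertices if they share a free link that is not in $Z$, or if they lie in the same class of some $\pi_j$. Exactly $\sum_j c_j$ components of $G_\cS\setminus X$ lie entirely within clusters of $\cA$. The other components correspond bijectively to the components of the summary graph, and corresponding components contain the same terminals.
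\end{proof}

\subsection{Dynamic programming}

A \textbf{patch} is a non-empty set of at most $q$ clusters that is connected under the neighbor relation. Every patch is the set of clusters visited by a walk of length at most $2q$, starting from any of its members. Hence each cluster belongs to only $2^{O(q)}$ patches.

We process the clusterings $\cC_0,\dots,\cC_m$ in order and maintain a \textbf{table} for each patch $\cS$ of the current clustering. For each pattern with $t\le q$, the table holds at most one \textbf{entry}, which is a subset of $E(\cS)$ with that pattern. An entry is stored implicitly, by its weight, its pattern, and pointers to the constituents from which it was assembled. All tables for $\cC_0$ are empty.

For any set $\cA$ of at most $q$ clusters, a \textbf{selection} for $\cA$ consists of one entry from the table of each component $\cA_j$, such that $\sum_j t_j\le q$. The empty set has exactly one selection. There are at most $4^q$ choices for the sequence $(t_1,\dots,t_p)$, and by Lemma~\ref{L:count}, each sequence allows at most $\prod_j 2^{O(|\cA_j|+t_j)}=2^{O(q)}$ choices of entries. So we can list all selections for $\cA$ in $2^{O(q)}$ time.

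Suppose $\cC_{i+1}$ is obtained by merging $Y_1$ and $Y_2$ into a cluster $Y$. If a patch $\cS$ of $\cC_{i+1}$ contains neither $Y$ nor a neighbor of $Y$, then it is also a patch of $\cC_i$, with the same graph $G_\cS$, and we keep its table.

For every other patch $\cS$, let $\cS^-$ be the set of clusters of $\cC_i$ that lie inside clusters of $\cS$. Then $|\cS^-|\le q+1$ and $E(\cS^-)=E(\cS)$. The graph $G_\cS$ is obtained from $G_{\cS^-}$ by replacing the terminals for $Y_1$ and $Y_2$, if either is present, with one terminal for $Y$. Thus the pattern of an edge set with respect to $\cS^-$ determines its pattern with respect to $\cS$. We build the table of $\cS$ as follows.
\begin{enumerate}
\item Enumerate every subset $\cA\subseteq\cS^-$ with $|\cA|\le q$, every selection for $\cA$ from the tables of $\cC_i$, and every set $Z$ of free links.
\item For each resulting assembly, compute its weight and its pattern with respect to $\cS$, using Lemma~\ref{L:assembly}.
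\item For each pattern with $t\le q$ that occurs, keep a lightest assembly.
\end{enumerate}

\begin{lemma}
\label{L:tabletime}
All tables can be computed in $2^{O(k)}n$ time.
\end{lemma}

\begin{proof}
Each of the $O(n)$ merges requires $2^{O(q)}$ new tables. For each one, we try at most $2^{q+1}$ sets $\cA$, at most $2^{O(q)}$ selections, and at most $2^{D(q+1)}$ sets $Z$. Every cluster keeps a list of the non-empty tables of the current patches that contain it. These lists have length $2^{O(q)}$, so we can find and replace tables by scanning them.
\end{proof}

\begin{lemma}
\label{L:invariant}
Let $\cS$ be a connected component of the set of split clusters of $\cC_i$. Then $\cS$ is a patch, and its table has an entry with the same pattern as $X^\circ\cap E(\cS)$ and with no greater weight.
\end{lemma}

\begin{proof}
Corollary~\ref{C:split} implies that $\cS$ is a patch. We prove the second claim by induction on $i$. It is vacuous for $\cC_0$, which has no split clusters.

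Let $\cS$ be a component of the split clusters of $\cC_{i+1}$. If its table was kept, then neither its clusters nor their neighbors changed in the last merge. So $\cS$ is also a component of the split clusters of $\cC_i$, and the induction hypothesis applies.

Otherwise, let $\cA$ be the set of split clusters in $\cS^-$. Every outside neighbor of $\cS^-$ lies in an outside neighbor of $\cS$ and is therefore unsplit. Hence each component $\cA_j$ of $\cA$ is a component of the set of all split clusters of $\cC_i$, and every free link joins two unsplit clusters. By Corollary~\ref{C:split}, we have $|\cA|\le q$, and $X^\circ\cap E(\cS)$ is the assembly of the sets $X^\circ\cap E(\cA_j)$ and some set $Z$ of free links.

Replace each set $X^\circ\cap E(\cA_j)$ with the entry given by the induction hypothesis. These entries form a selection by \eqref{E:q}, so the algorithm considers their assembly with $Z$. This assembly weighs no more than $X^\circ\cap E(\cS)$, and it has the same pattern by Lemma~\ref{L:assembly}. That pattern has $t\le q$, again by \eqref{E:q}, so the algorithm keeps an entry that is at least as light.
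\end{proof}

\subsection{Summing up}

It remains to handle the $O(g+k)$ clusters of $\cC_m$. When the genus is large, we use the following result.

\begin{lemma}[Thorup \cite{Thorup}]
\label{L:thorup}
A minimum $k$-cut of a simple graph with $N$ vertices and non-negative edge weights can be computed deterministically in $N^{O(k)}$ time.
\end{lemma}

\begin{theorem}
\label{T:main}
Let $G$ be an undirected graph of size $n$ with non-negative real edge weights, cellularly embedded on a surface of genus $g$. A minimum $k$-cut of $G$ can be computed deterministically in time
\[
2^{O(k)}n+\min\bigl\{2^{O(g+k)},\,(g+k)^{O(k)}\bigr\},
\]
and in particular in $2^{O(k)}n+g^{O(k)}$ time.
\end{theorem}

\begin{proof}
We compute the forest, the clusterings, and the tables in $2^{O(k)}n$ time, by Lemmas~\ref{L:foresttime}, \ref{L:clusters}, and~\ref{L:tabletime}. Now let $\cS=\cC_m$, so that $G_\cS=G$ and there are no terminals.

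For every set $\cA\subseteq\cC_m$ of at most $q$ clusters and every selection for $\cA$, we build a weighted graph $R$. Start with one vertex for each cluster outside $\cA$ and one edge for each free link, and then identify vertices that lie in a common class of some $\pi_j$. By the proof of Lemma~\ref{L:assembly}, the assembly of this selection with a set $Z$ of free links is a $k$-cut if and only if $R\setminus Z$ has at least $k-\sum_j c_j$ components. We compute a lightest such set $Z$, if one exists. Finally, we return the lightest assembly found.

The output is a $k$-cut. To see that it is optimal, let $\cA$ be the set of split clusters of $\cC_m$, and take the selection given by Lemma~\ref{L:invariant}. Let $Z^\circ$ be the set of free links contained in $X^\circ$. By Corollary~\ref{C:split} and Lemma~\ref{L:assembly}, the assembly of this selection with $Z^\circ$ has the same pattern as $X^\circ$ and has weight at most $\lambda$. So $Z^\circ$ is feasible for the corresponding graph $R$, and the output has weight at most $\lambda$.

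The clustering $\cC_m$ has $N=O(g+k)$ clusters and $O(N)$ links. There are at most $\min\{2^N,(N+1)^q\}$ sets $\cA$, each with $2^{O(q)}$ selections. For each graph $R$, we can find $Z$ in $2^{O(N)}$ time by exhaustive search. Alternatively, we can discard loops, merge parallel edges, connect $R$ with edges of weight zero, and apply Lemma~\ref{L:thorup} in $N^{O(k)}$ time. This proves the first time bound. Its second term is $2^{O(k)}$ when $g\le k$ and $g^{O(k)}$ when $g>k$.

To list the edges of the output, we follow the stored pointers. The entries we reach form a forest, and any two of them that were created at the same merge belong to disjoint patches. Each of these patches contains the merged cluster or one of its neighbors, so we reach at most $D+1$ entries per merge. The links we reach are disjoint. Listing the edges therefore takes $O(n)$ time.
\end{proof}

\begin{corollary}
A minimum $k$-cut of a planar graph with non-negative real edge weights can be computed deterministically in $2^{O(k)}n$ time. The same bound holds for graphs embedded on surfaces of genus $O(k)$.
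\end{corollary}

\section{Hardness in Large Genus}
\label{S:hard}

The standard reduction from \textsc{Clique} \cite{GH,DEFPR} shows that the genus term in Theorem~\ref{T:main} has the right form. We include a short weighted version for completeness.

\begin{theorem}
Unless the Exponential Time Hypothesis fails, there is no computable function $f$ such that minimum $k$-cuts in weighted surface graphs can be computed in $f(k)\,(g+2)^{o(k)}\,n^{O(1)}$ time.
\end{theorem}

\begin{proof}
Under this hypothesis, no algorithm decides in $f(\kappa)N^{o(\kappa)}$ time whether a simple graph with $N$ vertices has a clique of size $\kappa$ \cite{CHKX}. Given such a graph and an integer $\kappa\le N$, let $W=(\kappa+2)N$ and $k=\kappa+1$. Add a new vertex $a$, and join it to each old vertex $v$ by an edge of weight $W-\deg(v)$. Give every old edge weight $1$.

Every $k$-cut separates at least $\kappa$ old vertices from $a$. A cut that separates more than $\kappa$ of them has weight at least $(\kappa+1)(W-N)>\kappa W$. A $k$-cut that separates exactly $\kappa$ of them must isolate each one, which costs $\kappa W$ minus the number of edges among them. Hence the minimum weight is $\kappa W-\binom{\kappa}{2}$ if and only if the clique exists. Any rotation system embeds the new graph cellularly on a surface of genus $O(N^2)$, and the theorem follows.
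\end{proof}

We do not know whether the factor $2^{O(k)}$ can be made subexponential in planar graphs, or whether our result extends to all graphs with a fixed excluded minor. Our proof uses the embedding both to construct the forest and to reduce vertex degrees without losing sparsity.

\end{document}
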